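\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm, bottom=3cm, left=3.2cm, right=3.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Feas}{Feas}
\DeclareMathOperator{\Zero}{Zero}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Sg}{Sg}
\DeclareMathOperator{\E}{E}

\title{Near-Unanimity and the Approximability of\\ Minimum Cost Homomorphism Problems on Finite Domains}
\author{Claude}
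\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an approximability dichotomy for the minimum cost homomorphism problem (Min-Cost-Hom) and the minimum constraint satisfaction problem (Min-CSP) on all finite domains. Every such problem can either be approximated within $2^{O(\sqrt{\log n})}$ in randomised polynomial time, or cannot be approximated within $2^{\log^{1-\eps}n}$ for any $\eps>0$, unless NP has randomised quasi-polynomial algorithms.

The first case occurs exactly when a naturally associated set of relations has a near-unanimity polymorphism. If it has a majority polymorphism, the ratio improves to a polylogarithmic one. The dichotomy holds for all finite-valued languages, and for all general-valued languages in which a variable can be softly pinned to any value.

This extends to every finite domain the line that, in the Boolean classification of Khanna, Sudan, Trevisan and Williamson, separates Min UnCut and Min 2CNF Deletion from Nearest Codeword and Min Horn Deletion.
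\end{abstract}

\section{Introduction}

In a \emph{constraint satisfaction problem} (CSP) one has to give values from a finite domain to some variables so that prescribed tuples of variables land in prescribed relations. Once the set $\Gamma$ of available relations is fixed, the problem is in P or NP-complete. This was conjectured by Feder and Vardi~\cite{FV} and proved by Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk}.

We are concerned with minimisation versions of the CSP. In the \emph{minimum cost homomorphism problem}, Min-Cost-Hom$(\Gamma)$~\cite{GRYT}, all constraints must hold, and the input specifies a non-negative cost for every variable--value pair. In Min-CSP$(\Gamma)$ one minimises the weight of the violated constraints. Both are special cases of the \emph{valued CSP} (VCSP). The complexity of solving these problems exactly is now known. Takhanov~\cite{Tak} classified Min-Cost-Hom, Uppman~\cite{Upp} classified its extended version (where the unary costs are also restricted) on three elements, and Thapper and \v{Z}ivn\'y~\cite{TZ} classified finite-valued languages. The general case followed in~\cite{KO,KKR}.

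These classifications do not say how close to the optimum one can get when the problem is NP-hard. On two elements that question was treated by Khanna, Sudan, Trevisan and Williamson~\cite{KSTW}, and their answer contains a wide gap. Some problems, such as Vertex Cover, Min UnCut and Min 2CNF Deletion, can be approximated within $O(\sqrt{\log n})$~\cite{ACMM}. The others, such as Nearest Codeword and Min Horn Deletion, are hard to approximate within $2^{\log^{1-\eps}n}$.

On larger domains most work has concerned constant ratios. Dalmau, Krokhin and Manokaran~\cite{DKM} showed that a \emph{near-unanimity} (NU) polymorphism is necessary for a constant ratio for Min-CSPs with equality and constants. DeHaan, Huang and Lee~\cite{DHL} proved the same for Min-Cost-Hom, and showed that under the Unique Games Conjecture even a majority polymorphism is not sufficient. Constant ratios in the majority case were studied further by Kozik and \v{Z}ivn\'y~\cite{KZ}. For arbitrary NU languages, the robust algorithm of Dalmau, Kozik, Krokhin, Makarychev, Makarychev and Opr\v{s}al~\cite{DKKMMO} violates an $O(\eps^{1/k})$ fraction of the constraints when the optimum violates an $\eps$ fraction, with $k$ depending on the language. As an approximation ratio this is only polynomial.

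We show that the Boolean gap has a counterpart on every finite domain, and that near-unanimity marks its position. For a valued language $\Phi$ let $\Rel(\Phi)$ consist of the relations $\{t:f(t)<\infty\}$ and $\{t:f(t)=0\}$ for $f\in\Phi$. We say that $\Phi$ has \emph{soft constants} if for every value $a$ it contains a finite-valued unary function $\nu_a$ that vanishes exactly at $a$. The number of variables is denoted by $n$.

\begin{theorem}\label{t:main}
Let $\Phi$ be a finite valued language on a finite domain.
\begin{enumerate}
\item If $\Rel(\Phi)$ has an NU polymorphism, then VCSP$(\Phi)$ has a randomised $2^{O(\sqrt{\log n})}$-approximation algorithm. If $\Rel(\Phi)$ has a majority polymorphism, then the ratio can be improved to $(\log n)^{O(1)}$.
\item If $\Rel(\Phi)$ has no NU polymorphism and $\Phi$ has soft constants, then VCSP$(\Phi)$ has no randomised $2^{\log^{1-\eps}n}$-approximation algorithm for any $\eps>0$, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{(\log n)^{O(1)}})$.
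\end{enumerate}
\end{theorem}

Call a problem \emph{approximable} if it has a randomised $2^{O(\sqrt{\log n})}$-approximation algorithm, and \emph{hard} if it satisfies the conclusion of (2). Theorem~\ref{t:main} gives two complete classifications. Cores are defined in Section~\ref{s:cores}.

\begin{corollary}\label{c:main}
The following holds on every finite domain.
\begin{enumerate}
\item Min-Cost-Hom$(\Gamma)$ is approximable if $\Gamma$ has a conservative NU polymorphism, and hard otherwise.
\item Let $\Phi$ be finite-valued, as is the case for every Min-CSP. Then VCSP$(\Phi)$ is approximable if the core of $\Rel(\Phi)$ has an NU polymorphism, and hard otherwise.
\end{enumerate}
\end{corollary}

Both criteria are decidable~\cite{Barto}. We leave two questions open. We do not know whether a polylogarithmic ratio is possible for NU polymorphisms of arity greater than three. We also do not classify general-valued languages without soft constants; for those, only part (1) of Theorem~\ref{t:main} applies.

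The main work is the algorithm. It solves a linear program of Sherali--Adams type and discards values of small probability. The small errors that this causes add up along long chains of constraints. We stop them with randomly placed thresholds, and postpone every variable that is too close to a threshold to a finer scale. The difficulty is to show that the values chosen at coarse scales can be extended at finer ones. Near-unanimity reduces this to tree-shaped obstructions with boundedly many leaves, and we find an inequality that such trees inherit from one scale to the next. We lose a constant factor per scale, and use about $\sqrt{\log n}$ scales.

Several ingredients are borrowed. Thresholds on the masses of sets of values are used in the robust algorithms of~\cite{BK,DKKMMO}, and the latter also uses trees with few leaves. Our potentials are modelled on the directed metrics of~\cite{ACMM}. The consistency notion, and the way it is combined with absorption, are due to Kozik~\cite{Kozik}. The hardness proof combines a theorem of Barto~\cite{Barto} with a Label Cover reduction in the style of~\cite{ABSS}.

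Section~\ref{s:prelim} contains definitions. In Section~\ref{s:approx} we state the rounding theorem and derive the algorithms from it. Section~\ref{s:tools} develops the tools, and Section~\ref{s:cores} deduces Corollary~\ref{c:main}. The proof of Theorem~\ref{t:main} is completed in Section~\ref{s:main}. Some proofs are placed in Appendix~\ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

A \emph{valued language} on a finite set $D$ is a finite set $\Phi$ of functions $f:D^k\to\mathbb Q_{\ge0}\cup\{\infty\}$, where $k$ depends on $f$. The problem VCSP$(\Phi)$ is the following.
\begin{description}
\item[Instance:] A set $V$ of $n\ge2$ variables and a set of terms $(w,f,s)$, where $w$ is a positive rational, $f\in\Phi$, and $s$ is a tuple of variables of the same arity as $f$.
\item[Solution:] A map $\phi:V\to D$ such that $f(\phi(s))<\infty$ for every term.
\item[Measure:] The sum of $w f(\phi(s))$ over all terms, which is to be minimised.
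\end{description}
After merging repeated terms there are $n^{O(1)}$ of them. A \emph{randomised $\gamma$-approximation algorithm} runs in expected polynomial time and, if the instance has a solution, returns one whose expected measure is at most $\gamma$ times the optimum.

Relations are identified with $\{0,\infty\}$-valued functions. Then Min-Cost-Hom$(\Gamma)$ is the VCSP of the language consisting of $\Gamma$ and all unary $\{0,1\}$-valued functions.

\subsection{Notation}

We write $\Feas(f)=\{t:f(t)<\infty\}$ and $\Zero(f)=\{t:f(t)=0\}$. A \emph{constraint} is a pair $((x_1,\dots,x_k),R)$ of a scope and a $k$-ary relation. A variable may occupy several \emph{positions} of a scope. Projections of relations are denoted by $\pr$, and $\ol B$ is the complement of a subset $B$ of the domain. Logarithms are binary. Hidden constants depend only on the language.

\subsection{Polymorphisms}

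A relation is \emph{invariant} under an operation $g$ if it is closed under applying $g$ coordinate-wise. If this holds for all relations in $\Gamma$, then $g$ is a \emph{polymorphism} of $\Gamma$. An operation is \emph{conservative} if all unary relations are invariant under it. An operation $g$ of arity $r+1\ge3$ is an \emph{NU operation} if it returns $a$ whenever at least $r$ of its arguments equal $a$. For $r=2$ it is called a \emph{majority} operation.

Let $g$ be an $(r+1)$-ary NU operation on a finite set $A$. Invariant subsets of $A$ are called \emph{subuniverses}, and $\Sg(G)$ is the least subuniverse containing $G$. For invariant relations $R'\subseteq R$ we say that $R'$ \emph{absorbs} $R$ if $g$ returns a tuple of $R'$ whenever $r$ of its arguments are in $R'$ and the remaining one is in $R$. In particular, $\{a\}$ absorbs every subuniverse that contains $a$.

\begin{theorem}[\cite{BP,FV}]\label{t:bp}
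Let $R$ be invariant under $g$. A tuple belongs to $R$ if each of its projections to at most $r$ positions belongs to the corresponding projection of $R$. The CSP of any finite set of invariant relations has bounded width, and its solutions can be found in polynomial time.
\end{theorem}

\subsection{Reductions}

A \emph{normal instance} over $(A,g)$ consists of a set $X$ of variables, a set of unary and binary invariant constraints, and a subuniverse $Z_x$ and a weight $w_x\ge0$ for every $x\in X$. A solution is a map $\phi:X\to A$ that satisfies all constraints. Its measure is the sum of $w_x$ over all $x$ with $\phi(x)\notin Z_x$.

\begin{lemma}\label{l:normal}
If $\Rel(\Phi)$ has an $(r+1)$-ary NU polymorphism, then VCSP$(\Phi)$ reduces to normal instances over a fixed $(A,g)$ with $g$ of arity $r+1$. The number of variables grows polynomially, and the approximation ratio by a constant factor.
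\end{lemma}
\begin{proof}
Let $k$ be the largest arity in $\Phi$, let $A=D^k$, and let $g$ be the polymorphism acting coordinate-wise. Keep the original variables, with weight zero, and read their values from the first coordinate. For every term $(w,f,(v_1,\dots,v_h))$ add a variable $x$ of weight $w$. Require that the $i$th coordinate of $x$ is the value of $v_i$ for $i\le h$, and that these $h$ coordinates form a tuple of $\Feas(f)$. Let $Z_x$ express that they form a tuple of $\Zero(f)$. The positive finite values of functions in $\Phi$ lie between two positive constants, so the two measures agree up to a constant factor.
\end{proof}

\section{Approximable languages}\label{s:approx}

Fix $(A,g)$, where $g$ has arity $r+1$, and put $\alpha=|A|$. Consider a normal instance with $n$ variables and solution set $S\neq\emptyset$. The relation $S$ is invariant. Singletons are subuniverses, so by Theorem~\ref{t:bp} we can compute $\pr_Y S$ for all $Y\subseteq X$ with $|Y|\le r+1$.

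A \emph{fractional solution} is a family $\mu$ of probability distributions $\mu_Y$ on $\pr_Y S$, one for each such $Y$, in which $\mu_{Y'}$ is a marginal of $\mu_Y$ whenever $Y'\subseteq Y$. We write $\mu(x,B)$ for the probability that $x$ takes a value in $B$, and $\Pr_\mu$ for probabilities of events that involve at most $r+1$ variables.

\begin{theorem}\label{t:round}
Given a rational fractional solution $\mu$, one can sample in expected polynomial time a solution $\phi\in S$ such that for every variable $x$ and every subuniverse $Z$,
\[
\Pr[\phi(x)\notin Z]\le 2^{O(\sqrt{\log n})}\bigl(\mu(x,\ol Z)+1/n\bigr).
\]
If $r=2$, then the bound can be replaced by $(\log n)^{O(1)}\mu(x,\ol Z)$.
\end{theorem}

The general bound is proved in Section~\ref{s:main}, and the bound for $r=2$ in Appendix~\ref{s:majority}. Both samplers use uniformly random real numbers. These enter only through comparisons, so their bits can be generated as they are needed.

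\begin{corollary}\label{c:alg}
Part (1) of Theorem~\ref{t:main} holds.
\end{corollary}
\begin{proof}
By Lemma~\ref{l:normal} we may consider a normal instance. Let OPT be its optimum, and let $w^*$ be the largest weight paid by some fixed optimal solution, or $0$ if it pays nothing. We try all candidates for $w^*$ and return the best solution found.

For every $x$ with $w_x>w^*$, add the constraint $x\in Z_x$ and set $w_x=0$. For the right guess the optimum is unchanged, and $\sum_xw_x\le n\,\mathrm{OPT}$. Use linear programming to find a fractional solution that minimises $\sum_xw_x\mu(x,\ol{Z_x})$. Its value is at most OPT. Now apply Theorem~\ref{t:round}.
\end{proof}

\section{Tools}\label{s:tools}

We first show how to extend a partial assignment to a new group of variables. We then introduce the numerical quantities with which the conditions for such an extension are verified.

A \emph{list instance} $J$ consists of variables $x$ with non-empty subuniverses $H_x$, the \emph{lists}, and of invariant constraints. Relations are always understood to be intersected with the product of the relevant lists. We call $J$ \emph{1-consistent} if each relation projects onto the full list at each of its positions.

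A \emph{step} from $x_i$ to $x_{i'}$ is a constraint $((x_1,\dots,x_k),R)$ with two chosen positions $i,i'$. Its relation is $\pr_{i,i'}R$. A \emph{walk} $p$ is a sequence of consecutive steps, and its relation is the composition of theirs. We write $B+p$ for the image of a set $B$ under this relation, $p+q$ for concatenation, and $kp$ for $k$ repetitions. A 1-consistent instance is \emph{$pq$-consistent} if for every variable $x$ and all walks $p,q$ from $x$ to $x$ there is $k\ge0$ such that
\[
a\in\{a\}+k(p+q)+p\qquad\text{for all }a\in H_x .
\]

\begin{theorem}[Kozik~\cite{Kozik}]\label{t:kozik}
Every $pq$-consistent list instance has a solution.
\end{theorem}

Kozik proves this for all languages of bounded width, and allows $k$ to depend on $a$. Repeated variables in scopes are harmless, since they can be replaced by copies tied together with equality constraints.

A \emph{tree} of $J$ is a finite instance made of copies of variables and constraints of $J$ whose incidence multigraph is a tree. If $J$ is 1-consistent, then any solution of a connected part of a tree extends to the whole tree. An instance $J'$ \emph{absorbs} $J$ if it has the same variables and scopes, and each of its lists and relations absorbs the corresponding one of $J$. The next result is essentially contained in~\cite{Kozik}. We derive the form we need in Appendix~\ref{s:absorb}.

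\begin{proposition}\label{p:absorb}
Let $J$ be $pq$-consistent and let $J'$ absorb $J$. If every tree of $J'$ has a solution, then $J'$ has a solution.
\end{proposition}

We apply it in the following situation.

\begin{definition}\label{d:layer}
Let $U$ and $W$ be disjoint sets of variables, with a list $H_x$ for every $x\in W$. Let $\mathcal C$ be a finite set of invariant constraints on $U\cup W$, each involving a variable of $W$.

The \emph{restriction} $\hat R$ of a constraint $R$ of $\mathcal C$ is obtained by imposing the lists at all positions occupied by $W$. Projecting the restrictions to these positions gives a list instance $J$ on $W$, the \emph{layer}.

Given a tree of $J$, replace each of its constraints by the corresponding restriction. Use a fresh copy, called a \emph{port}, for every position occupied by $U$. Choose between $1$ and $r$ ports and project the solution set to them. The result, viewed as a constraint on the variables of $U$ that these ports copy, is a \emph{derived constraint}.
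\end{definition}

Derived constraints are invariant and have arity at most $r$.

\begin{lemma}\label{l:extend}
Assume that the layer $J$ is $pq$-consistent and that $\phi:U\to A$ satisfies all derived constraints. Then $\phi$ extends to an assignment of $U\cup W$ that satisfies $\mathcal C$ and has $\phi(x)\in H_x$ for $x\in W$.
\end{lemma}
\begin{proof}
Define $J'$ like $J$, but fix the positions occupied by $U$ to their values under $\phi$ before projecting. Since $g$ is an NU operation, $J'$ absorbs $J$.

Consider a tree of $J'$. If it has no ports, it is a tree of $J$ and has a solution. Otherwise it has a solution if and only if the values that $\phi$ gives to the ports form a tuple of the invariant relation that the expanded tree defines on all its ports. The projections of this relation to at most $r$ ports are derived constraints, so Theorem~\ref{t:bp} shows that they do. Now apply Proposition~\ref{p:absorb}.
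\end{proof}

If a variable occupies a position in each of two constraints, we can \emph{join} the constraints there. The two positions become one, all other positions are kept apart, and the new relation consists of the pairs of tuples that agree at the common position.

\begin{lemma}\label{l:shape}
If the layer $J$ is 1-consistent, then every derived constraint can be built by joins and projections from at most $2r$ copies of restrictions and at most $2r$ relations of walks in $J$.
\end{lemma}
\begin{proof}
Let $T_0$ be the smallest subtree of the incidence tree that contains the constraints carrying the chosen ports. By 1-consistency, the constraints outside $T_0$ can be dropped without changing the derived constraint. Call a node of $T_0$ special if it carries a chosen port or has degree at least three in $T_0$. All leaves carry chosen ports, so there are at most $2r$ special nodes. They divide $T_0$ into fewer than $2r$ paths. The non-special constraints on each path can be replaced by the relation of the walk that they form.
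\end{proof}

The next lemma is our way of establishing $pq$-consistency. Integer vectors are ordered coordinate-wise.

\begin{lemma}\label{l:pq}
Let $J$ be 1-consistent with lists $H_x=\Sg(G_x)$. Assume that $\kappa$ assigns an integer vector $\kappa(x,B)$ to each variable $x$ and each $B\subseteq A$, that $\kappa$ is monotone in $B$, and that
\begin{enumerate}
\item $\kappa(x,B)=\kappa(x,B')$ implies $B\cap G_x=B'\cap G_x$;
\item $\kappa(y,B+p)\ge\kappa(x,B)$ for every walk $p$ from $x$ to $y$ and every $B\subseteq H_x$.
\end{enumerate}
Then $J$ is $pq$-consistent.
\end{lemma}
\begin{proof}
Let $p,q$ be walks from $x$ to $x$, and let $a\in G_x$. Put $B_k=\{a\}+k(p+q)$ and $B=\bigcup_{k\ge0}B_k$. Then $B+(p+q)=\bigcup_{k\ge1}B_k$ is a subset of $B$. By monotonicity and (2) the two sets have the same $\kappa$. By (1) we get $a\in B_k$ for some $k\ge1$, and hence for infinitely many $k$.

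Along the sequence $B_0,\,B_0+p,\,B_1,\,B_1+p,\dots$ the value of $\kappa$ never decreases. It takes finitely many values, so it is eventually constant. By (1), $a\in B_k+p$ for all large $k$. Choose a $k$ that works for all $a\in G_x$. The elements $a$ for which $(a,a)$ lies in the relation of $k(p+q)+p$ form a subuniverse, which therefore contains $H_x$.
\end{proof}

Now fix a fractional solution $\mu$. For $x,y\in X$ and $B,C\subseteq A$ let
\[
\rho\bigl((x,B),(y,C)\bigr)=\Pr\nolimits_\mu[x\in B,\,y\notin C]+\Pr\nolimits_\mu[x\notin B,\,y\in C].
\]
Any three variables have a joint distribution, so $\rho$ is a pseudometric on $2^\alpha n$ points. By Bourgain's theorem~\cite{Bou}, in the algorithmic form of~\cite{LLR}, we can find in expected polynomial time a map $e$ from these points to $\mathbb Q^d$, with $d=O(\log^2n)$, such that
\[
\rho(\xi,\eta)/O(\log n)\le\|e(\xi)-e(\eta)\|_1\le\rho(\xi,\eta).
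\]
In particular there is $L\ge1$, with $L=O(\log^3n)$, such that $e(\xi)$ and $e(\eta)$ always differ by at least $\rho(\xi,\eta)/L$ in some coordinate.

\begin{definition}
For $u\in[-1,1]^d$, the function $\psi(x,B)=\mu(x,B)+\langle u,e(x,B)\rangle$ is called a \emph{potential}. We put $c_\psi=1$ if $u=0$, in which case $\psi=\mu$, and $c_\psi=2$ otherwise.
\end{definition}

We have $\mu(x,B)-\mu(y,C)=\Pr_\mu[x\in B,y\notin C]-\Pr_\mu[x\notin B,y\in C]$. The second summand of a potential is 1-Lipschitz with respect to $\rho$, so
\begin{equation}\label{e:key}
\psi(x,B)-\psi(y,C)\le c_\psi\Pr\nolimits_\mu[x\in B,\,y\notin C].
\end{equation}
Hence $\psi(x,B)$ is monotone in $B$, the value $\psi(x,A)$ does not depend on $x$, and
\begin{equation}\label{e:cap}
\psi(x,B\cap C)\ge\psi(x,B)-c_\psi\,\mu(x,\ol C).
\end{equation}

The following property is the one that passes from scale to scale. For a $k$-ary relation $R$ and sets $\mathbf B=(B_1,\dots,B_k)$ write $R[\mathbf B]=R\cap(B_1\times\dots\times B_k)$.

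\begin{definition}\label{d:good}
Fix a set $\Psi$ of potentials with $\mu\in\Psi$. A constraint $((x_1,\dots,x_k),R)$ is \emph{$\eps$-good} if for all $\psi\in\Psi$, all $B_1,\dots,B_k\subseteq A$, and all positions $i,i'$, equal or not,
\[
\psi\bigl(x_{i'},\pr_{i'}R[\mathbf B]\bigr)\ \ge\ \psi(x_i,B_i)-c_\psi\Bigl(\eps+\sum_{l\ne i}\mu(x_l,\ol{B_l})\Bigr).
\]
\end{definition}

A good constraint need not be a constraint of the input.

\begin{lemma}\label{l:calc}
The following hold.
\begin{enumerate}
\item Every projection of $S$ to at most $r$ variables is $0$-good.
\item Projections of $\eps$-good constraints are $\eps$-good.
\item Imposing a list $H$ at one position of an $\eps$-good constraint, occupied by $x$, gives an $(\eps+\mu(x,\ol H))$-good constraint.
\item A join of an $\eps$-good and an $\eps'$-good constraint is $(\eps+\eps')$-good.
\item Let $R$ be a binary constraint on $(x,y)$, and write $B+R$ for the image of $B$. Assume that $\psi(y,B+R)\ge\psi(x,B)-c_\psi\eps$ for all $B\subseteq A$ and $\psi\in\Psi$, and that the same holds for the inverse of $R$. Then $R$ is $\eps$-good.
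\end{enumerate}
\end{lemma}

The verification is in Appendix~\ref{s:calc}.

\section{Cores}\label{s:cores}

A set of relations is a \emph{core} if all its unary polymorphisms are bijective. Every set of relations on $D$ has a unary polymorphism that retracts $D$ onto a subset $D'$ on which the induced relations form a core. This core is unique up to isomorphism. Passing to it lets us add soft constants to any finite-valued language.

\begin{proposition}\label{p:core}
Let $\Phi$ be finite-valued, and let $D'$ carry the core of $\Rel(\Phi)$. Let $\Phi'$ consist of the restrictions to $D'$ of the functions in $\Phi$, together with soft constants. Then VCSP$(\Phi)$ and VCSP$(\Phi')$ reduce to each other with a constant-factor loss in the approximation ratio.
\end{proposition}
\begin{proof}
Composing an assignment with a unary polymorphism of $\Rel(\Phi)$ keeps zero terms at zero. It therefore increases the measure by at most a constant factor. So we may restrict all assignments to $D'$, which gives the reduction from $\Phi$ to $\Phi'$.

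Conversely, take an instance of VCSP$(\Phi')$ of total weight $w_0$. Add variables $z_a$ for $a\in D'$. Let $F$ be the sum of $f(z_{a_1},\dots,z_{a_k})$ over all $f\in\Phi$ and all $(a_1,\dots,a_k)\in\Zero(f)\cap(D')^k$. Add $w_0F$ to the measure. Replace each term $w\nu_a(x)$ by $w$ times a copy of $F$ in which $x$ is substituted for $z_a$. Setting $z_a=a$ shows that the optimum grows by at most a constant factor.

Now take an assignment of the new instance with values in $D'$. If $F>0$, then its measure is $\Omega(w_0)$, while any assignment of the old instance has measure $O(w_0)$. If $F=0$, then $a\mapsto z_a$ is an automorphism of the core. After composing with its inverse we may assume that $z_a=a$. The copy of $F$ that replaces $\nu_a(x)$ then vanishes only if the map that sends $a$ to the value of $x$, and fixes everything else, is a polymorphism of the core. Such a map is bijective, so $x$ has the value $a$. Hence the old measure is at most a constant times the new one.
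\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main} from Theorem~\ref{t:main}]
The language of Min-Cost-Hom$(\Gamma)$ has soft constants, and its associated relations are those of $\Gamma$ together with all unary relations. This gives (1). For (2), apply Theorem~\ref{t:main} to the language $\Phi'$ of Proposition~\ref{p:core}, and note that NU operations preserve singletons.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

We first prove the general bound in Theorem~\ref{t:round}. Put
\[
m=\lceil\sqrt{\log n}\,\rceil,\qquad \Lambda=9r(r+1)2^m,\qquad Q=4^\alpha,
\]
so that $\Lambda^m\ge n$. For $j\ge1$ let
\[
\eps_j=\Lambda^{-j},\qquad t_j=\frac{\eps_j}{4r},\qquad \delta_j=(r+1)\eps_{j+1}.
\]
Since $\Lambda>8r(r+1)$, we have
\begin{equation}\label{e:par}
\delta_j<t_j/2\qquad\text{and}\qquad 2r\delta_j+2r(t_j+\eps_{j+1})\le\eps_j .
\end{equation}

Let $\Psi$ consist of $\mu$ and $Q+1$ further potentials, whose vectors $u$ are uniform in $[-1,1]^d$. For $j=1,\dots,m$ let $\theta_j$ be uniform in $[0,t_j)$. All these choices are independent. Define
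\[
G^j_x=\{a\in A:\mu(x,\{a\})>\eps_{j+1}/\alpha\}.
\]
This set is non-empty, and its complement has mass at most $\eps_{j+1}$. We say that $x$ is \emph{$j$-regular} if the following two statements hold.
\begin{description}
\item[R1:] Whenever $B\cap G^j_x\ne B'\cap G^j_x$, some $\psi\in\Psi$ has $|\psi(x,B)-\psi(x,B')|\ge t_j$.
\item[R2:] For all $B\subseteq A$ and $\psi\in\Psi$, the distance from $\psi(x,B)$ to $\theta_j+t_j\mathbb Z$ is greater than $2\delta_j$.
\end{description}
The \emph{level} of $x$ is the least $j\le m$ for which $x$ is $j$-regular. If $x$ has level $j$, we put $H_x=\Sg(G^j_x)$. If $x$ has no level, we put $H_x=A$.

The sampler computes these lists and uses Theorem~\ref{t:bp} to find some $\phi\in S$ with $\phi(x)\in H_x$ for all $x$. We must show that such a solution exists, and that the lists are usually small.

\begin{lemma}\label{l:exists}
For every outcome of the random choices there is $\phi\in S$ with $\phi(x)\in H_x$ for all $x$.
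\end{lemma}
\begin{proof}
Let $X_j$ be the set of variables of level at most $j$. We prove the following by induction on $j=0,\dots,m$.
\begin{quote}
There is an assignment of $X_j$ that respects the lists and satisfies every invariant $\eps_{j+1}$-good constraint of arity at most $r$ on $X_j$.
\end{quote}
For $j=0$ there is nothing to prove. For $j\ge1$ let $U=X_{j-1}$ and $W=X_j\setminus U$, and let $\phi$ be the assignment of $U$ given by induction. It satisfies the required constraints that lie inside $U$, since $\eps_{j+1}\le\eps_j$. Let $\mathcal C$ consist of the remaining required constraints, and let $J$ be the layer from Definition~\ref{d:layer}. We check the hypotheses of Lemma~\ref{l:extend}. By Lemma~\ref{l:calc}(3), every restriction $\hat R$ is $\delta_j$-good.

\emph{The layer is 1-consistent.} Let $x\in W$ and $a\in G^j_x$. Applying R1 to $\{a\}$ and $\emptyset$, and using~\eqref{e:key}, gives $\mu(x,\{a\})\ge t_j/2>\delta_j$. Suppose that $x$ occupies position $i$ of $\hat R$. Goodness, with $\psi=\mu$ and all $B_l=A$, gives $\mu(x,\pr_i\hat R)\ge1-\delta_j$. So the subuniverse $\pr_i\hat R\subseteq H_x$ contains $G^j_x$, and therefore equals $H_x$.

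\emph{The layer is $pq$-consistent.} Let
\[
\kappa(x,B)=\Bigl(\bigl\lfloor(\psi(x,B)-\theta_j)/t_j\bigr\rfloor\Bigr)_{\psi\in\Psi}.
\]
This is monotone in $B$, and R1 gives condition (1) of Lemma~\ref{l:pq}. If $p$ is a single step from $x$ to $y$, then goodness gives $\psi(y,B+p)\ge\psi(x,B)-2\delta_j$. By R2 such a decrease does not reach a point of $\theta_j+t_j\mathbb Z$. Hence
\begin{equation}\label{e:mono}
\kappa(y,B+p)\ge\kappa(x,B)\qquad\text{for }B\subseteq H_x .
\end{equation}
This inequality has no error term, so it holds for walks of any length. Lemma~\ref{l:pq} now applies.

\emph{The derived constraints are $\eps_j$-good.} Let $p$ be a walk from $x$ to $y$, and let $B\subseteq A$. By~\eqref{e:mono} and~\eqref{e:cap},
\[
\psi(y,B+p)\ge\psi(x,B\cap H_x)-t_j\ge\psi(x,B)-c_\psi(t_j+\eps_{j+1}).
\]
The same holds for the reversed walk. By Lemma~\ref{l:calc}(5), the relation of $p$ is $(t_j+\eps_{j+1})$-good. Lemma~\ref{l:shape}, parts (2) and (4) of Lemma~\ref{l:calc}, and~\eqref{e:par} now show that every derived constraint is $\eps_j$-good.

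By the induction hypothesis $\phi$ satisfies all derived constraints, so Lemma~\ref{l:extend} completes the induction step.

By Lemma~\ref{l:calc}(1), the resulting assignment of $X_m$ satisfies the projections of $S$ to all sets of at most $r$ variables of $X_m$. By Theorem~\ref{t:bp} it belongs to $\pr_{X_m}S$, so it extends to a member of $S$.
\end{proof}

\begin{lemma}\label{l:prob}
For every variable $x$ and every $j\in\{0,\dots,m\}$, the probability that $x$ is not $i$-regular for any $i\in\{1,\dots,j\}$ is at most $2^{O(m)}\Lambda^{-j}$.
\end{lemma}
\begin{proof}
Let $b$ be the number of $i\le m$ for which R1 fails at $x$. This number depends only on $\Psi$. Given $\Psi$, statement R2 fails independently for different $i$, each time with probability at most
\[
(Q+2)2^\alpha\cdot\frac{4\delta_i}{t_i}=\frac K\Lambda,\qquad\text{where }K=16r(r+1)(Q+2)2^\alpha .
\]
The probability in the lemma is therefore at most $K^m\Lambda^{-j}\E[\Lambda^b]$. It remains to bound the expectation.

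Consider the pairs $P=(B,B')$ of subsets of $A$ for which $\rho_P=\mu(x,B\triangle B')$ is positive. There are at most $Q$ of them. Put
\[
s_P=\max_{\psi\in\Psi}|\psi(x,B)-\psi(x,B')|\le2\rho_P .
\]
If $P$ witnesses the failure of R1 at $i$, then $s_P<t_i$ and $\rho_P>\eps_{i+1}/\alpha$. Thus $s_P<\Lambda^{-i}<\alpha\Lambda\rho_P$. If this happens for $b_P$ values of $i$, then $\Lambda^{b_P}\le\alpha\Lambda^2\rho_P/s_P$. Since $b\le Q\max_Pb_P$, we get
\[
\Lambda^b\le\sum_P\bigl(\alpha\Lambda^2\rho_P/s_P\bigr)^Q .
\]

The vectors $e(x,B)$ and $e(x,B')$ differ by at least $\rho_P/L$ in some coordinate. Conditioning on the other coordinates of $u$, we see that a random potential satisfies $|\psi(x,B)-\psi(x,B')|\le\rho_P/z$ with probability at most $L/z$. Hence $\Pr[\rho_P/s_P\ge z]\le(L/z)^{Q+1}$, and integration gives $\E[(\rho_P/s_P)^Q]\le(Q+1)L^Q$. Consequently
\[
\E[\Lambda^b]\le Q(Q+1)(\alpha\Lambda^2L)^Q=2^{O(m)}.\qedhere
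\]
\end{proof}

\begin{proof}[Proof of the general bound in Theorem~\ref{t:round}]
Let $\ell=\mu(x,\ol Z)$. Let $j$ be the largest number in $\{1,\dots,m\}$ with $\eps_{j+1}\ge\alpha\ell$, or $0$ if there is none. If $x$ has level $i\le j$, then $G^i_x\subseteq Z$, and so $\phi(x)\in H_x\subseteq Z$. By Lemma~\ref{l:prob},
\[
\Pr[\phi(x)\notin Z]\le2^{O(m)}\Lambda^{-j}.
\]
If $j=m$, then $\Lambda^{-j}\le1/n$. Otherwise $\eps_{j+2}<\alpha\ell$, so $\Lambda^{-j}<\alpha\Lambda^2\ell=2^{O(m)}\ell$.
\end{proof}

We turn to hardness. A \emph{Label Cover} instance consists of a bipartite graph $(U,V,E)$, label sets $\Sigma$ for $U$ and $\{1,\dots,k\}$ for $V$, and a map $\pi_{uv}:\Sigma\to\{1,\dots,k\}$ for every edge $uv$. The graph has no isolated vertices, and all vertices in $U$ have the same degree. A labelling $\lambda$ satisfies $uv$ if $\pi_{uv}(\lambda(u))=\lambda(v)$. The \emph{value} is the largest fraction of edges that a labelling satisfies.

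By the PCP theorem and parallel repetition~\cite{Raz} (see~\cite{AL}), for every $\eps'>0$ there is a quasi-polynomial reduction from SAT to distinguishing Label Cover instances of size $N$ and value $1$ from those of value at most $2^{-\log^{1-\eps'}N}$.

\begin{lemma}\label{l:hard}
Assume that $\Phi$ has soft constants and that $\Rel(\Phi)$ has no NU polymorphism. Given a Label Cover instance and a rational $\delta\in(0,1)$, one can construct in polynomial time an instance of VCSP$(\Phi)$ with the following properties. If the value is $1$, then there is a solution of measure $O(|U|)$. If the value is at most $\delta$, then every solution has measure $\Omega(|U|/\delta)$.
\end{lemma}

The construction is given in Appendix~\ref{s:hard}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Part (1) is Corollary~\ref{c:alg}. For part (2), choose $0<\eps'<\min(\eps,1)$ and apply Lemma~\ref{l:hard} with $\delta$ equal to $2^{-\log^{1-\eps'}N}$, rounded up to a power of two. The resulting instance has $n=N^{O(1)}$ variables, so $2^{\log^{1-\eps}n}=o(1/\delta)$. By Markov's inequality, an algorithm with this ratio distinguishes the two cases with bounded error. It therefore decides SAT in randomised quasi-polynomial time.
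\end{proof}

\appendix
\section{Proofs}\label{s:proofs}

\subsection{Proof of Proposition~\ref{p:absorb}}\label{s:absorb}

We need the following theorem of Barto, Kozik and Willard.

\begin{theorem}[\cite{BKW}]\label{t:diag}
Let $H$ be a non-empty subuniverse, and let $R'\subseteq R\subseteq H^k$ be invariant. Assume that $R'$ absorbs $R$, that $R'$ projects onto $H$ at every position, and that $R$ contains all constant tuples over $H$. Then $R'$ contains a constant tuple.
\end{theorem}

If one instance absorbs another, then its solution set absorbs the solution set of the other, and the same holds for their projections. We use this without further mention.

\begin{claim}\label{cl:ac}
Let $I$ be a 1-consistent list instance and let $I'$ absorb $I$. If every tree of $I'$ has a solution, then the lists of $I'$ can be shrunk so that it becomes 1-consistent and still absorbs $I$.
\end{claim}
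\begin{proof}
A tree of $I'$ with a distinguished copy of $x$ defines a non-empty set of possible values for that copy. Gluing two trees at their distinguished copies intersects these sets. So there is a least such set $H'_x$, defined by some tree $T_x$. Over $I$ the same tree defines the whole list $H_x$, so $H'_x$ absorbs $H_x$.

Given a constraint with scope $(x_1,\dots,x_k)$, form a tree by attaching a copy of $T_{x_l}$ at each position $l$. By minimality, every value in $H'_{x_i}$ occurs at position $i$ in some solution of this tree. Thus the lists $H'_x$ make $I'$ 1-consistent.
\end{proof}

\begin{claim}\label{cl:sac}
In the situation of Claim~\ref{cl:ac}, assume also that every value in every list of $I$ occurs in a solution of $I$. Then $I'$ has a solution.
\end{claim}
\begin{proof}
Choose inclusion-minimal lists $H'_x$ as in Claim~\ref{cl:ac}, and impose them on $I'$. Fix $x$. Suppose that for every $a\in H'_x$ some tree of $I'$ has no solution in which all copies of $x$ take the value $a$. Take the disjoint union of these trees. Let $R'$ and $R$ be the relations that it defines on the copies of $x$ over $I'$ and over $I$, respectively.

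By 1-consistency, $R'$ projects onto $H'_x$ at every position. Solutions of $I$ lift to its trees, so $R$ contains all constant tuples over $H_x$. Apply Theorem~\ref{t:diag} to $R'$ and the restriction of $R$ to $H'_x$. It gives a constant tuple in $R'$, which is a contradiction.

So for some $a$ all trees remain solvable when the list of $x$ is replaced by $\{a\}$. This list absorbs $H_x$, so Claim~\ref{cl:ac} and minimality give $H'_x=\{a\}$. All lists are therefore singletons, and by 1-consistency they form a solution.
\end{proof}

Now let $J$ and $J'$ be as in the proposition. Choose inclusion-minimal lists $H'_x$ as in Claim~\ref{cl:ac}, and impose them on $J'$. By Theorem~\ref{t:kozik} it suffices to show that $J'$ is $pq$-consistent.

Fix $x$ and walks $p,q$ from $x$ to $x$. Choose $k$ so that the relation $P$ of $k(p+q)+p$ in $J$ contains $(a,a)$ for all $a\in H_x$. Let $P'$ be the relation of the same walk in $J'$. Then $P'$ absorbs $P$, and both its projections equal $H'_x$. Hence $F=\{a:(a,a)\in P'\}$ absorbs $H_x$.

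Take any tree. Form $I$ from its version over $J$ by adding the constraint $((x',x'),P)$ for every copy $x'$ of $x$. Form $I'$ in the same way from $J'$ and $P'$. The added constraints do not change the solution set of $I$, so every value occurs in a solution of $I$. The instance $I'$ is 1-consistent and absorbs $I$. By Claim~\ref{cl:sac} it has a solution.

Thus every tree of $J'$ remains solvable when the list of $x$ is replaced by $F$. Claim~\ref{cl:ac} and minimality give $F=H'_x$, as required. \qed

\subsection{Proof of Lemma~\ref{l:calc}}\label{s:calc}

(1) Let $R$ be the projection, and draw a tuple from the distribution that $\mu$ puts on it. If its $i$th entry lies in $B_i$ and its $i'$th entry does not lie in $\pr_{i'}R[\mathbf B]$, then some entry $l\ne i$ lies outside $B_l$. Now use~\eqref{e:key} and the union bound.

(2) Take $B_l=A$ at the omitted positions.

(3) Let $l$ be the position, and replace $B_l$ by $B_l\cap H$. If $l\ne i$, the sum in Definition~\ref{d:good} grows by at most $\mu(x,\ol H)$. If $l=i$, use~\eqref{e:cap}.

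(4) Let $R$ be $\eps$-good and $R'$ be $\eps'$-good, and let them be joined at a position $z$. Fix sets $B_l$ for all positions of the join. Let $\sigma'$ be the sum of $\mu(x_l,\ol{B_l})$ over the positions $l\ne z$ of $R'$. By symmetry there are two cases.

Suppose that $i$ and $i'$ are both positions of $R$, where $z$ is allowed. Let $C$ be the projection of $R'$ to $z$ after the sets $B_l$, $l\ne z$, have been imposed. Apply goodness of $R'$ from $z$ to $z$, with $\psi=\mu$ and the set $A$ at $z$. This gives $\mu(x_z,\ol C)\le\eps'+\sigma'$. The effect of $R'$ on the positions of $R$ is to impose the list $C$ at $z$. So the required inequality follows from the argument for (3).

Suppose that $i\ne z$ is a position of $R$ and $i'\ne z$ is a position of $R'$. Let $C$ be the projection of $R$ to $z$ after the sets $B_l$ have been imposed at all its positions. Apply goodness of $R$ from $i$ to $z$. Then apply goodness of $R'$ from $z$ to $i'$, with the set $C$ at $z$. The sum of the two inequalities is the required one.

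(5) By symmetry let $i'=2$. We have $\pr_2R[\mathbf B]=(B_1+R)\cap B_2$. For $i=1$, use the assumption and~\eqref{e:cap}. For $i=2$, the assumption with $\psi=\mu$ gives $\mu(y,\ol{B_1+R})\le\mu(x,\ol{B_1})+\eps$, and we use~\eqref{e:cap} again. \qed

\subsection{Proof of Theorem~\ref{t:round} for majority operations}\label{s:majority}

For $r=2$ the derived constraints come from paths. This allows us to replace goodness by an exact condition, and to avoid losing a factor at every scale.

Let $\Psi$ consist of $\mu$ and the $d$ potentials given by the unit vectors. For $i\ge1$ let $t_i=2^{-i}$, let the $\theta_i$ be independent and uniform in $[0,t_i)$, and put
\[
\kappa_i(x,B)=\Bigl(\bigl\lfloor(\psi(x,B)-\theta_i)/t_i\bigr\rfloor\Bigr)_{\psi\in\Psi}.
\]

Fix $x$. List its values of positive mass as $a_1,\dots,a_k$, with masses $\mu_1\ge\dots\ge\mu_k$, and put $\mu_{k+1}=0$. For $1\le h\le k$ let $G^h=\{a_1,\dots,a_h\}$, and let $j(h)$ be the least $i$ with $t_i\le\mu_h/(2L)$. Put $j(0)=0$.

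If $B\cap G^h\ne B'\cap G^h$, then $e(x,B)$ and $e(x,B')$ differ by at least $\mu_h/L$ in some coordinate. Then either $\mu$ or the potential of this coordinate differs by at least $\mu_h/(2L)$ on the two sets. Hence
\begin{equation}\label{e:sep}
\kappa_{j(h)}(x,B)=\kappa_{j(h)}(x,B')\quad\text{implies}\quad B\cap G^h=B'\cap G^h .
\end{equation}

Say that $h$ \emph{fails at $i$} if $i\le j(h)$ and $\kappa_i(x,B\cap G^h)\ne\kappa_i(x,B)$ for some $B$. By~\eqref{e:cap}, $k$ never fails. Take the least $h$ that does not fail at any $i$. Give $x$ the level $j(h)$ and the list $H_x=\Sg(G^h)$. Levels are polynomially bounded in the size of $\mu$. As before, the sampler returns some $\phi\in S$ that respects the lists.

\emph{Such a solution exists.} Call an invariant binary constraint $R$ on $(x,y)$ \emph{$j$-exact} if $\kappa_i(y,B+R)\ge\kappa_i(x,B)$ for all $i\le j$ and $B\subseteq A$, and the same holds for its inverse. Compositions of $j$-exact constraints are $j$-exact. By~\eqref{e:key}, the binary projections of $S$ are $j$-exact for every $j$.

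We show by induction that the variables of level at most $j$ have an assignment, within their lists, that satisfies all $j$-exact constraints on them. Let $U$ consist of the variables of level below $j$, and $W$ of those of level $j$. Let $\mathcal C$ consist of the $j$-exact constraints on $U\cup W$ that involve $W$.

For $x\in W$ and $i\le j$ we have $\kappa_i(x,B\cap H_x)=\kappa_i(x,B)$, by monotonicity and the choice of $h$. So every restriction $\hat R$ is $j$-exact. If $\hat R$ is on $(x,y)$ with $y\in W$, then
\[
\kappa_j(y,A+\hat R)\ge\kappa_j(x,A)=\kappa_j(y,A).
\]
By monotonicity and~\eqref{e:sep}, the subuniverse $A+\hat R$ contains the generators of $H_y$. The same applies to the inverse of $\hat R$, so the layer is 1-consistent. It is $pq$-consistent by Lemma~\ref{l:pq} with $\kappa=\kappa_j$.

A derived constraint with two ports is a composition of restrictions and their inverses. It is therefore $j$-exact, and in particular $(j-1)$-exact, so it is satisfied by induction. A derived constraint with one port is a unary projection of some $\hat R$. It follows from the composition of $\hat R$ with its inverse. Lemma~\ref{l:extend} now completes the induction step. By Theorem~\ref{t:bp}, the final assignment lies in $S$.

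\emph{The lists are usually small.} Fix $x$ again. Let $P_h$ be the probability that $1,\dots,h$ all fail, so that $P_0=1$. By~\eqref{e:cap}, $h$ fails at $i$ with probability at most $(d+1)2^\alpha\cdot2\alpha\mu_{h+1}/t_i$.

If $h$ fails at $i$, then $j(l-1)<i\le j(l)$ for some $l\le h$. The event that $1,\dots,l-1$ all fail depends only on $\theta_1,\dots,\theta_{j(l-1)}$, so it is independent of $\theta_i$. Moreover, $\sum_{i\le j(l)}1/t_i\le8L/\mu_l$. With $M=16\alpha2^\alpha(d+1)L=O(\log^5n)$ we obtain
\[
P_h\le\sum_{l=1}^hP_{l-1}\cdot M\,\frac{\mu_{h+1}}{\mu_l}.
\]
Since $\mu_1\ge1/\alpha$, induction gives $P_h\le\alpha(M+1)^h\mu_{h+1}$.

If $a_1,\dots,a_k$ all lie in $Z$, then $H_x\subseteq Z$. Otherwise let $a_{h+1}$ be the first one outside $Z$. Then $H_x\subseteq Z$ unless $1,\dots,h$ all fail, and this has probability at most $\alpha(M+1)^\alpha\mu(x,\ol Z)$. \qed

\subsection{Proof of Lemma~\ref{l:hard}}\label{s:hard}

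Barto~\cite{Barto} proved that a finite set of relations on a finite domain has an NU polymorphism if its polymorphisms include J\'onsson terms. It follows that $\Rel(\Phi)$ has no ternary polymorphisms $d_1,\dots,d_h$ that satisfy
\begin{equation}\label{e:jon}
\begin{aligned}
d_1(x,x,y)&=x, & d_i(x,y,y)&=d_{i+1}(x,x,y) &&(i<h),\\
d_h(x,y,y)&=y, & d_i(x,y,x)&=x &&(i\le h).
\end{aligned}
\end{equation}
These are the directed J\'onsson terms of~\cite{KKMM}. They would give the ordinary J\'onsson terms $x,\ d_1(x,y,z),\ d_1(x,z,z),\ \dots,\ d_h(x,y,z),\ d_h(x,z,z)$. Note also that $|D|\ge2$.

We first allow the relations of $\Rel(\Phi)$, which include the singletons, as hard constraints. Equalities are realised by identifying variables.

\emph{The gadget.} A \emph{block} is a family of variables indexed by $D^2$, so its value is a binary operation on $D$. Let $\mathsf x$ and $\mathsf y$ denote the first and second binary projection. A \emph{link} from a block $P$ to a block $P'$, with \emph{control} block $C$, has variables $t(a,b,c)$ indexed by $D^3$. Its constraints express that $t$ is a polymorphism of $\Rel(\Phi)$ and that
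\[
P(a,b)=t(a,a,b),\qquad P'(a,b)=t(a,b,b),\qquad C(a,b)=t(a,b,a).
\]
A link has constant size. Taking the three ternary projections for $t$ shows that $(P,P',C)$ can have each of the values
\begin{equation}\label{e:three}
(\mathsf x,\mathsf x,\mathsf x),\qquad(\mathsf x,\mathsf y,\mathsf y),\qquad(\mathsf y,\mathsf y,\mathsf x).
\end{equation}
On the other hand, no chain of links whose controls all equal $\mathsf x$ can lead from $\mathsf x$ to $\mathsf y$, since its operations $t$ would satisfy~\eqref{e:jon}.

\emph{The instance.} For every $u\in U$ and $\sigma\in\Sigma$ introduce a block $C_{u,\sigma}$ with cost $\sum_{a,b\in D}\nu_a(C_{u,\sigma}(a,b))$. This cost is zero if $C_{u,\sigma}=\mathsf x$, and otherwise it lies between two positive constants.

For every $v\in V$ introduce blocks $P_{v,0},\dots,P_{v,k}$, and require $P_{v,0}=\mathsf x$ and $P_{v,k}=\mathsf y$. For every edge $uv$ and every $i\in\{1,\dots,k\}$, connect $P_{v,i-1}$ to $P_{v,i}$ by a chain with fresh intermediate blocks. The chain has one link for each $\sigma\in\pi_{uv}^{-1}(i)$, and this link has control $C_{u,\sigma}$. If $\pi_{uv}^{-1}(i)$ is empty, identify the two end blocks.

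\emph{Value $1$.} Let $\lambda$ satisfy all edges. Put $C_{u,\sigma}=\mathsf y$ if $\sigma=\lambda(u)$, and $C_{u,\sigma}=\mathsf x$ otherwise. Put $P_{v,i}=\mathsf x$ for $i<\lambda(v)$, and $P_{v,i}=\mathsf y$ otherwise. A chain with $i\ne\lambda(v)$ has equal ends, and all its controls equal $\mathsf x$. A chain with $i=\lambda(v)$ leads from $\mathsf x$ to $\mathsf y$, and exactly one of its controls equals $\mathsf y$. By~\eqref{e:three} all chains can be satisfied. The measure is $O(|U|)$.

\emph{Value at most $\delta$.} Take any solution, and let $L_u=\{\sigma:C_{u,\sigma}\ne\mathsf x\}$. For every $v$ there is an $i$ such that $L_u$ meets $\pi_{uv}^{-1}(i)$ for all neighbours $u$ of $v$. Otherwise we could choose, for each $i$, a chain from $P_{v,i-1}$ to $P_{v,i}$ whose controls all equal $\mathsf x$, and together these chains would lead from $\mathsf x$ to $\mathsf y$.

Label $v$ with such an $i$, and label each $u$ with a uniformly random element of $L_u$. Since the vertices in $U$ have equal degrees, the expected fraction of satisfied edges is at least
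\[
\frac1{|U|}\sum_{u\in U}\frac1{|L_u|}\ \ge\ \frac{|U|}{\sum_u|L_u|}.
\]
Hence $\sum_u|L_u|\ge|U|/\delta$, and the measure is $\Omega(|U|/\delta)$.

\emph{Removing the hard constraints.} Replace a constraint $\Zero(f)$ by a term $f$ of weight $|U|/\delta$. Replace a constraint $\Feas(f)$ by a term $f$ whose weight is the reciprocal of the number of constraints. The measure of the solution constructed for value $1$ grows by $O(1)$. Every solution of the new instance either satisfies all the former hard constraints or has measure $\Omega(|U|/\delta)$. So both properties are preserved. \qed

\end{document}
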